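# The block sets conjecture holds, with block size independent of the number of colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the block sets conjecture of Leader, Russell and Walters. We obtain the strong form conjectured by Ivan, Leader and Walters, in which the block size depends only on the template and not on the number of colours. Equivalently, every finite group has the uniform Hales–Jewett property that Kanellopoulos and Karamanlis established for solvable groups. The proof reduces the problem to an identity in groups, which we prove by induction from $S_{m-1}$ to $S_m$.

## 1. Introduction

### 1.1. The problem

A *template* is a word $T$ of length $m$ over a finite alphabet $A$. Choose disjoint sets $I_1,\dots,I_m\subseteq[n]$, each of size $d\ge1$, and fix a letter at each remaining position. For each rearrangement $T'$ of $T$, form a word in $A^n$ by writing $T'_j$ at every position of $I_j$. These words form a *block set* with template $T$ and *block size* $d$.

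The *block sets conjecture* of Leader, Russell and Walters [LRW] states that for every $T$ and $r$ there are $d$ and $n$ such that every $r$-colouring of $A^n$ contains a monochromatic block set with template $T$ and block size $d$. The point is that $d$ is fixed before the colouring is chosen. Without this requirement the statement follows from the Hales–Jewett theorem.

They showed that the conjecture is equivalent to a Hales–Jewett type statement for all finite groups [LRW, Conjecture C]. It is also equivalent to the following geometric statement. For every finite Euclidean set $X$ with a transitive symmetry group and every $r$, some rescaled Cartesian power of $X$ contains a monochromatic copy of $X$ in every $r$-colouring.

Ivan, Leader and Walters [ILW1, Conjecture 4] conjectured further that $d$ can be chosen independently of $r$. Kanellopoulos and Karamanlis [KK] had introduced the corresponding property of a finite group, the *$d$-uniform Hales–Jewett property*. They asked whether any non-solvable group has it, and posed a question whose positive answer would give it for all finite groups [KK, §8].

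### 1.2. Previous results

Templates with two distinct letters are handled by Ramsey's theorem. Leader, Russell and Walters [LRW] proved their conjecture for the templates $12^s3^t$, with $d$ depending on $r$. Building on Kříž [Kr], Kanellopoulos and Karamanlis [KK] proved the group statement for solvable groups, with $d$ independent of $r$. This covers the template $1234$.

Ivan, Leader and Walters [ILW1] showed that $d=2$ suffices for $123^t$, and that no single $d$ suffices for all templates. They list $112233$ and $12345$ as open cases even when $d$ may depend on $r$. See [ILW2] and [P1] for more recent discussion of the two conjectures.

On the Euclidean side there was major progress in 2026. Pálvölgyi [P2] gave a spherical set that is not Ramsey. OpenAI [O] characterised Ramsey sets by a tensor criterion (see [Sa] for the statement), which transitive sets satisfy. A further proof that transitive sets are Ramsey, found by ChatGPT, is announced in [P2]; I have not seen it. These statements allow the monochromatic copy to lie anywhere in $\mathbb R^n$. The block sets conjecture requires it to lie in a Cartesian power of the given set, and the strong form also requires a scale independent of $r$.

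### 1.3. New results

We prove both conjectures. The relative order of the positions in the blocks can also be fixed in advance.

**Theorem A.** *For every $m$ there are $d\ge1$ and a sequence $j_1,\dots,j_{md}$, containing each element of $[m]$ exactly $d$ times, with the following property. For every $r$ there is $n$ such that, for every $r$-colouring of $[m]^n$, there are words $w_0,\dots,w_{md}$ for which the $m!$ words*
$$w_0\,\pi(j_1)\,w_1\,\pi(j_2)\cdots\pi(j_{md})\,w_{md}\qquad(\pi\in S_m)$$
*lie in $[m]^n$ and have the same colour. Consequently every template of length $m$ satisfies the block sets conjecture with block size $d$, for every number of colours.*

**Theorem B.** *Let a finite group $G$ act on a finite nonempty set $X$. There is a nonempty sequence $h_1,\dots,h_d$, containing all elements of $G$ equally often, with the following property. For every $r$ there is $n$ such that, for every $r$-colouring of $X^n$, there are words $w_0,\dots,w_d$ for which*
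$$W(x)=w_0\,(h_1x)\,w_1\cdots(h_dx)\,w_d$$
*lies in $X^n$ and has a colour depending only on the orbit of $x$.*

Taking $X=G$ shows that every finite group has the $d$-uniform Hales–Jewett property for some $d$. This proves [LRW, Conjecture C] and answers both questions of [KK].

**Corollary C.** *Let $X$ be a finite metric space with a transitive isometry group. There is $d$ such that for every $r$ there is $n$ with the following property. For every $1\le p<\infty$, every $r$-colouring of the $\ell_p$-product $X^n$ contains a monochromatic copy of $X$ dilated by $d^{1/p}$. In particular, if $X$ is Euclidean, every $r$-colouring of $d^{-1/2}X^n$ contains a monochromatic congruent copy of $X$.*

These results follow from a theorem about groups.

**Theorem D.** *Let $G$ be a finite group, $\Gamma$ any group, and $b:G\to\Gamma$ any function. There are $d\ge1$, $h_1,\dots,h_d\in G$ and $c_0,\dots,c_d\in\Gamma$ such that*
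$$c_0\,b(h_1x)\,c_1\,b(h_2x)\cdots b(h_dx)\,c_d=1\qquad\text{for all }x\in G.$$

The difficulty in Theorem D is that inverses of the factors $b(h_ix)$ are not allowed.

### 1.4. Method

The groups $G$ satisfying Theorem D are closed under subgroups and extensions (§2), so it is enough to pass from $S_{m-1}$ to $S_m$. For $m\ge5$, a group built from $S_{m-1}$ by these operations cannot map onto $S_m$. In §4 we construct an approximate substitute for such a map. It makes errors, but within any ball of a prescribed radius all its errors are the same transposition.

A function invariant under that transposition does not see these errors. In §§5–6 we show that, in a minimal counterexample, suitable functions invariant under different transpositions can be deformed into one another in harmless steps. In §7 we carry out these deformations in the gaps between errors of different types, and obtain an exact identity.

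Several tools are borrowed.

- The orbit and extension arguments in §2 are algebraic versions of those in [Kr] and [KK].
- The ultrafilter facts in §3 are standard [HS]. As I recall it, [O] also proceeds by transferring identities in groups to colourings.
- The construction in §4 is modelled on contracting self-similar groups such as Grigorchuk's; see [Ne].
- The commutator argument in Lemma 5.1 is familiar from subdirect products [BHMS].

Apart from the ultrafilter facts, the proof is self-contained.

## 2. Positive words and good groups

We write $e$ for the identity of a finite group $G$, and $1$ for that of a coefficient group $\Gamma$. For a set $X$, the group $\Gamma^X$ has pointwise multiplication. We identify $\Gamma$ with the constant functions.

If $G$ acts on $X$ on the left, put
$$f_h(x)=f(hx)\qquad(f\in\Gamma^X,\ h\in G).$$
The map $f\mapsto f_h$ is an automorphism fixing the constants, and $(f_h)_g=f_{hg}$. A *positive word in $f$* is a function
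$$c_0f_{h_1}c_1\cdots f_{h_d}c_d\qquad(d\ge1,\ h_i\in G,\ c_i\in\Gamma).$$
A positive word in a positive word in $f$ is again a positive word in $f$.

Let $G$ act on itself by left multiplication. For $b:G\to\Gamma$, let $M(b)$ be the submonoid of $\Gamma^G$ generated by the constants and all the $b_h$. It is invariant under each map $f\mapsto f_h$.

In a submonoid of a group, every factor of a unit is a unit: if $fgh=u$, then $g^{-1}=hu^{-1}f$. Thus **the non-units form a two-sided ideal**, possibly empty.

**Lemma 2.1.** *The monoid $M(b)$ is a group if and only if some positive word in $b$ is constant. In that case some positive word in $b$ equals $1$.*

*Proof.* If $M(b)$ is a group, then $b\cdot b^{-1}=1$ can be written as a positive word. Conversely, if a positive word is constant, then some $b_h$ is a unit. Applying the automorphisms $f\mapsto f_g$ shows that every $b_{hg}$ is a unit. ∎

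Call a finite group $G$ *good* if $M(b)$ is a group for every $\Gamma$ and every $b:G\to\Gamma$. Theorem D says that every finite group is good.

**Lemma 2.2.** *Let a good group $G$ act on a finite set $X$, and let $f\in\Gamma^X$. Then some positive word in $f$ is constant on each orbit. Its constants may be taken in the subgroup generated by $f(X)$.*

*Proof.* Replace $\Gamma$ by that subgroup. Suppose a positive word $F$ in $f$ is constant on each of several orbits, and let $Gx$ be another orbit. Apply goodness to $g\mapsto F(gx)$. This gives a positive word in $F$ that is constant on $Gx$. It is still constant on each earlier orbit. Start with $F=f$ and treat the orbits in turn. ∎

**Lemma 2.3.** *The group $S_2$ is good. Subgroups of good groups are good. If $H\lhd G$ and both $H$ and $G/H$ are good, then $G$ is good.*

*Proof.* If $S_2=\{e,s\}$, the positive word $b\,b(e)^{-1}b_s$ has the constant value $b(s)$.

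Let $H\le G$ with $G$ good, and let $b:H\to\Gamma$. Choose representatives $\gamma$ of the left cosets of $H$, and put $b'(\gamma h)=b(h)$. The restriction of $b'_{\gamma h}$ to $H$ is $b_h$. So a constant positive word in $b'$ restricts to a constant positive word in $b$.

For the last claim, let $b:G\to\Gamma$. Lemma 2.2, for $H$ acting on $G$, gives a positive word $F$ in $b$ that factors through $G/H$. Since $G/H$ is good, some positive word in $F$ is constant. ∎

**Lemma 2.4.** *Let $X$ be finite and $u,v\in\Gamma^X$. There is an expression*
$$T(\xi,\eta)=\zeta_1c_1\zeta_2\cdots c_{d-1}\zeta_d\qquad(d\ge1,\ \zeta_i\in\{\xi,\eta\})$$
*such that $T(u,v)=T(v,u)$. Its constants lie in the subgroup generated by the values of $u$ and $v$.*

*Proof.* Let $S_2$ exchange two disjoint copies of $X$. Apply Lemma 2.2 to the function equal to $u$ on one copy and to $v$ on the other. Then delete the first and last constants. ∎

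## 3. From identities to colourings

In this section we deduce Theorems A and B and Corollary C from Theorem D.

For a semigroup $S$, let $\beta S$ be the set of ultrafilters on $S$. Identify elements of $S$ with principal ultrafilters. We use two standard facts [HS, Chapters 1, 2 and 4].

1. The rule
$$C\in\mathfrak p\mathfrak q\iff\{s:\{t:st\in C\}\in\mathfrak q\}\in\mathfrak p$$
defines an associative product on $\beta S$ that extends the product of $S$.
2. There is an idempotent $\mathfrak p\in\beta S$ such that $\mathfrak p(\beta S)\mathfrak p$ is a group with identity $\mathfrak p$. Any minimal idempotent will do.

*Proof of Theorem B.* Let $S$ be the semigroup of nonempty words over $X$. Take $\mathfrak p$ as above, put $\Gamma=\mathfrak p(\beta S)\mathfrak p$, and define $f(x)=\mathfrak p x\mathfrak p$.

By Theorem D and Lemma 2.2, some positive word $F=c_0f_{h_1}c_1\cdots f_{h_d}c_d$ is constant on each orbit. Replacing $F$ by $\prod_{g\in G}F_g$, we may assume that all elements of $G$ occur equally often among the $h_i$. This sequence has been chosen without reference to any colouring. Since $\mathfrak pc_i=c_i\mathfrak p=c_i$, we have
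$$F(x)=c_0\,(h_1x)\,c_1\cdots(h_dx)\,c_d\quad\text{in }\beta S.$$

Colour $S$ with finitely many colours. Let $C_x$ be the colour class belonging to the ultrafilter $F(x)$. It depends only on the orbit of $x$. We choose $w_0,w_1,\dots$ in turn so that, for $0\le i\le d$ and all $x\in X$,
$$\{s:\ w_0(h_1x)\cdots w_{i-1}(h_ix)\,s\in C_x\}\ \in\ c_i\,(h_{i+1}x)\cdots(h_dx)\,c_d.$$
For $i=0$ this says $C_x\in F(x)$. Suppose it holds for some $i<d$. For each $x$, the set of $w_i$ that make it hold for $i+1$ belongs to $c_i$, by the product rule. These finitely many sets have a common element, which we take as $w_i$.

For $i=d$, the displayed sets all belong to $c_d$, and we take $w_d$ in their intersection. Then $W(x)\in C_x$ for every $x$.

Finally, fix $r$. If for every $n$ some $r$-colouring of $X^n$ admitted no such $W$, the union of these colourings would be an $r$-colouring of $S$ admitting none. This is impossible. ∎

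*Proof of Theorem A.* Apply Theorem B with $G=X=S_m$. Pull back a colouring of $[m]^n$ along the letter map $\lambda(g)=g^{-1}(1)$. Put $j_i=h_i^{-1}(1)$. All elements of $[m]$ occur equally often among the $j_i$, and $\lambda(h_ix)=x^{-1}(j_i)$. So the images of the words $W(x)$ are the required words, with $\pi=x^{-1}$.

For a template $T$ of length $m$, pull back once more along the letter map $j\mapsto T_j$. ∎

*Proof of Corollary C.* Apply Theorem B to the isometry group of $X$. In each of the $d$ variable positions, the letters of $W(x)$ and $W(y)$ are at distance $\operatorname{dist}(x,y)$. In all other positions they agree. ∎

It remains to prove Theorem D. By Lemma 2.3 and Cayley's theorem, it is enough to show by induction that every $S_m$ is good.

**From now on $m\ge3$, $G=S_m$, and $S_{m-1}$ is good.**

## 4. An approximation with only one kind of error in each ball

Let $\mathcal T$ be the set of transpositions in $G$. Let $\Phi$ be the free product of groups of order two, with one generator $[\tau]$ for each $\tau\in\mathcal T$. Write $|w|$ for word length in $\Phi$. Let $\rho:\Phi\to G$ be the homomorphism $[\tau]\mapsto\tau$.

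Given a right action of $\Phi$ on a set $\Omega$ and a map $\varphi:\Omega\to G$, define the *error*
$$\varepsilon(\omega,w)=\varphi(\omega)\,\rho(w)\,\varphi(\omega w)^{-1}.$$
It satisfies
$$\varepsilon(\omega,ww')=\varepsilon(\omega,w)\,\varepsilon(\omega w,w').\tag{1}$$

**Proposition 4.1.** *For every $L$ there are a finite nonempty right $\Phi$-set $\Omega$ and a map $\varphi:\Omega\to G$ such that:*

*(a) the permutation group induced by $\Phi$ on $\Omega$ is good;*

*(b) for each $\omega\in\Omega$ there is $\tau_\omega\in\mathcal T$ with $\varepsilon(\omega,w)\in\{e,\tau_\omega\}$ whenever $|w|\le L$.*

*Proof.* An *automaton* will mean a pair $(\Omega,\varphi)$ satisfying (a), together with an *output* map $\kappa:\Omega\times\Phi\to\Phi$ such that
$$\kappa(\omega,ww')=\kappa(\omega,w)\,\kappa(\omega w,w'),\qquad\rho(\kappa(\omega,w))=\varepsilon(\omega,w).\tag{2}$$

*Composition.* Given automata $(\Omega,\varphi,\kappa)$ and $(\Omega',\varphi',\kappa')$, feed the output of the first into the second. That is, on $\Omega\times\Omega'$ define
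$$\begin{aligned}
(\omega,\omega')w&=(\omega w,\ \omega'\kappa(\omega,w)),\\
\varphi''(\omega,\omega')&=\varphi'(\omega')\varphi(\omega),\\
\kappa''((\omega,\omega'),w)&=\kappa'(\omega',\kappa(\omega,w)).
\end{aligned}$$
Substitution shows that this is an action and that (2) holds. Let $H,H',H''$ be the groups induced on $\Omega$, $\Omega'$ and $\Omega\times\Omega'$. The kernel of the natural surjection $H''\to H$ acts on each fibre $\{\omega\}\times\Omega'$ by elements of $H'$. It therefore embeds in $(H')^\Omega$. By Lemma 2.3, $H''$ is good, so the composite is an automaton.

*Two basic automata.* For $i\in\{1,2\}$, let $G_i\cong S_{m-1}$ be the stabiliser of the point $i$. Define $\mathcal A_i$ by $\Omega=G_i$, $\varphi(g)=g$, and
$$\begin{array}{lll}
g[\tau]=g\tau,&\kappa(g,[\tau])=1&\text{if }\tau\in G_i,\\
g[\tau]=g,&\kappa(g,[\tau])=[g\tau g^{-1}]&\text{if }\tau\notin G_i.
\end{array}$$
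Reading $[\tau]$ twice restores the state and gives trivial output. Hence these rules extend to $\Phi$, and they satisfy (2). The induced permutation group is $G_i$, which is good.

*Contraction.* Let $\mathcal A$ be $\mathcal A_1$ followed by $\mathcal A_2$. Suppose the letter $[\tau]$ gives nontrivial output at the state $(g,g')$. Then $\tau$ moves the point $1$, and so does $g\tau g^{-1}$. The transposition $g\tau g^{-1}$ must also move the point $2$. Therefore
$$\tau=g^{-1}(1\ 2)g.$$
In this case the output is a single letter and the state does not change.

In a reduced word, the next letter differs from $[\tau]$ and is read at the same state. So it gives trivial output. Thus $\mathcal A$ satisfies
$$|\kappa(\omega,w)|\le\lceil|w|/2\rceil.$$

Now compose $j\ge1$ copies of $\mathcal A$, where $2^j\ge2L$. In the resulting automaton, every word of length at most $2L$ has output of length at most one, from every state. If $|w|,|w'|\le L$, then $\kappa(\omega,w)$, $\kappa(\omega,w')$ and
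$$\kappa(\omega,w)^{-1}\kappa(\omega,w')=\kappa(\omega w,w^{-1}w')$$
all have length at most one. So if the first two are both nontrivial, they are the same generator. Applying $\rho$ gives (b). ∎

## 5. A minimal counterexample

Suppose, for a contradiction, that $G$ is not good.

### 5.1. The choice of counterexample

For $K\le G$, call a function $b$ on $G$ *$K$-periodic* if $b(xk)=b(x)$ for all $x\in G$ and $k\in K$. If $b$ is $K$-periodic, so is every element of $M(b)$. We make two extremal choices, in this order.

- Choose $K$ maximal among the subgroups for which there are a group $\Gamma$ and a $K$-periodic $b:G\to\Gamma$ with $M(b)$ not a group.
- Choose $Y\subseteq G$ of least size such that, for some $\Gamma$ and some $K$-periodic $b$, the restriction $M(b)|_Y\subseteq\Gamma^Y$ is not a group.

Fix such a $b$. Since $M(b)$ contains the constants, $|Y|\ge2$. Distinct elements of $Y$ lie in distinct cosets $xK$, since otherwise a duplicated coordinate could be deleted.

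We now normalise $Y$ and $b$. The monoids $M(b)|_Y$ and $M(b)|_{hY}$ are isomorphic, so we may assume $e\in Y$. Some $b_h|_Y$ is a non-unit. Replacing $b$ by $b_h\,b(h)^{-1}$ does not change $M(b)$. So we may assume that $b(e)=1$ and that $b|_Y$ is a non-unit.

Let $G_0=\langle Y,K\rangle$. Choose representatives $\gamma$ of its left cosets, including $e$. Put $b'(\gamma g)=b(g)$ for $g\in G_0$, and regard $b'$ as a function into $\Gamma'=\langle b(G_0)\rangle$. It is $K$-periodic. The monoid $M(b')|_Y$ lies in $M(b)|_Y$ and contains the non-unit $b|_Y$, so it is not a group. Replace $(b,\Gamma)$ by $(b',\Gamma')$.

Every element of $G_0$ is a product of elements of $Y\cup K$, and $b(e)=1$. It follows that $\Gamma$ is now generated by the elements
$$b(gy)\,b(g)^{-1}\qquad(g\in G_0,\ y\in Y\setminus\{e\}).\tag{3}$$

We fix the following notation:

- $M=M(b)$, $\bar f=f|_Y$, and $\bar M=M|_Y$;
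- $\Lambda$ is the subgroup of $\Gamma^Y$ generated by $\bar M$;
- $I$ is the ideal of non-units of $\bar M$.

The group $\Lambda$ is finitely generated, and $\bar M\ne\Lambda$. The ideal $I$ contains no constant. By minimality of $Y$, the restriction of $\bar M$ to any proper subset of $Y$ is a group.

For distinct $x,y\in Y$, let
$$R_{x,y}=\{t(x):t\in\Lambda,\ t(y)=1\}.$$
This subgroup is normal in $\Gamma$, because $\Lambda$ contains the constants. Taking $t=\overline{b_h}\,b(hy)^{-1}$ shows that
$$b(hx)\,b(hy)^{-1}\in R_{x,y}\qquad(h\in G).\tag{4}$$

### 5.2. A subgroup on which the coordinates are independent

**Lemma 5.1.** *There is a normal subgroup $N\lhd\Gamma$ such that $N^Y\subseteq\Lambda$ and the image of $M$ in $(\Gamma/N)^G$ is a group.*

*Proof.* Call a normal subgroup $R\lhd\Gamma$ *reachable* if, for every $f\in M$, some positive word in $f$ is constant modulo $R$.

*Each $R_{x,y}$ is reachable.* By (4), $b$ is $\langle K,x^{-1}y\rangle$-periodic modulo $R_{x,y}$. Hence so is every $f\in M$. Since $x^{-1}y\notin K$, the claim follows from maximality of $K$ and Lemma 2.1, applied over $\Gamma/R_{x,y}$.

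*If $R$ and $R'$ are reachable, so is $R\cap R'$.* First take a positive word that is constant modulo $R$. Then take a positive word in it that is constant modulo $R'$. The latter is still constant modulo $R$.

*If $R$ is reachable, so is $[R,R]$.* Take a positive word $F$ in $f$ that is constant modulo $R$. Multiplying by a constant, assume that $F$ takes values in $R$. The value at $x$ of $\prod_{h\in G}F_h$ is the product of all the $F(g)$, $g\in G$, in some order. Modulo $[R,R]$ this does not depend on $x$.

Let $R=\bigcap_{x\ne y}R_{x,y}$. Let $R^{(j)}$ denote its derived series, with $R^{(0)}=R$, and put $N=R^{(|Y|)}$. Then $N$ is reachable. By Lemma 2.1, the image of $M$ modulo $N$ is a group.

For $x\in Y$ and nonempty $J\subseteq Y\setminus\{x\}$, consider the subgroup
$$R_{x,J}=\{t(x):t\in\Lambda,\ t|_J=1\}.$$
If $t$ is trivial on $J$ and $t'$ is trivial at $y$, their commutator is trivial on $J\cup\{y\}$. Hence $[R_{x,J},R_{x,y}]\subseteq R_{x,J\cup\{y\}}$. By induction, $R^{(|J|-1)}\subseteq R_{x,J}$.

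Taking $J=Y\setminus\{x\}$, we see that $\Lambda$ contains every $N$-valued function supported at $x$. These functions, for $x\in Y$, generate $N^Y$. ∎

### 5.3. An element whose powers dominate

For $y\in Y$ and $a\in\Gamma$, let $\delta_y(a)\in\Gamma^Y$ equal $a$ at $y$ and $1$ elsewhere. Put
$$P_y=\{a\in\Gamma:\delta_y(a)\in\bar M\}.$$
This is a submonoid of $\Gamma$, and it is closed under conjugation. For every $t\in\Gamma^Y$,
$$t\,\delta_y(a)=\delta_y\big(t(y)\,a\,t(y)^{-1}\big)\,t.\tag{5}$$

**Lemma 5.2.** *There is $z\in P_e$ such that $Z=\delta_e(z)$ has the following property. For every $t\in\Lambda$, both $Z^nt$ and $tZ^n$ lie in $\bar M$ for all sufficiently large $n$.*

*Proof.* **Step 1.** *For every $t\in\Lambda$ and $y\in Y$, there is $a\in P_y$ with $\delta_y(a)t\in\bar M$.*

Fix $y$. The set of $t$ with this property contains $\bar M$, and it is closed under products by (5). So it suffices to treat $t=u^{-1}$ with $u\in\bar M$. The restriction of $\bar M$ to $Y\setminus\{y\}$ is a group. Hence there is $u'\in\bar M$ with $u'u=\delta_y(a)$ for some $a$. Then $a\in P_y$ and $\delta_y(a)u^{-1}=u'\in\bar M$.

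For a subgroup $A\le\Gamma$, call a subgroup $\Lambda'\le\Lambda$ *$(A,y)$-bounded* if there is $z\in P_y$ with the following property. For each $t\in\Lambda'$ there is a product $a$ of $A$-conjugates of $z$, possibly empty, such that $\delta_y(a)t\in\bar M$. We will show that $\Lambda$ is $(\{1\},e)$-bounded.

**Step 2.** *If $\Lambda'\le\Lambda$ is finitely generated and $t(y)\in A$ for all $t\in\Lambda'$, then $\Lambda'$ is $(A,y)$-bounded.*

Let $t_1,\dots,t_k$ generate $\Lambda'$ as a monoid. By Step 1, choose $a_i\in P_y$ with $\delta_y(a_i)t_i\in\bar M$. Put $z=a_1\cdots a_k$. Since $P_y$ is closed under conjugation, $za_i^{-1}\in P_y$. So $\delta_y(z)t_i\in\bar M$ for every $i$.

For $t=t_{i_1}\cdots t_{i_s}$, multiply the corresponding elements $\delta_y(z)t_{i_j}$ and use (5) to move the factors $\delta_y(z)$ to the left. They are conjugated only by elements of $A$, as required.

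**Step 3.** *Let $x,y\in Y$ be distinct and let $A,A'\le\Gamma$. Suppose $A$ is generated by finitely many elements of $A'\cup R_{x,y}$. If $\Lambda$ is $(A,x)$-bounded, then it is $(A',y)$-bounded.*

Let $z\in P_x$ witness the hypothesis. For each of the given generators $s$ of $A$, choose $t^{(s)}\in\Lambda$ with $t^{(s)}(x)=s$ and $t^{(s)}(y)\in A'$. If $s\in A'$, the constant $s$ will do. If $s\in R_{x,y}$, use the definition of $R_{x,y}$.

Let $\Lambda'$ be generated by these elements and $\delta_x(z)$. By Step 2, it is $(A',y)$-bounded, with some witness $z'$. By (5), it contains $\delta_x(a)$ for every product $a$ of $A$-conjugates of $z$.

Given $t\in\Lambda$, choose such an $a$ with $\delta_x(a)t\in\bar M$. Since $\delta_x(a)^{-1}\in\Lambda'$, there is a product $a'$ of $A'$-conjugates of $z'$ with $\delta_y(a')\delta_x(a)^{-1}\in\bar M$. Multiplying these two elements gives $\delta_y(a')t\in\bar M$.

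**Step 4.** *Removing the conjugators.*

By (3) and (4), $\Gamma$ has generators $s_1,\dots,s_k$ with $s_i\in R_{y_i,e}$ for some $y_i\in Y\setminus\{e\}$. Put $A_i=\langle s_{i+1},\dots,s_k\rangle$, so that $A_0=\Gamma$ and $A_k=\{1\}$.

By Step 2, $\Lambda$ is $(A_0,e)$-bounded. If it is $(A_{i-1},e)$-bounded, then Step 3 shows that it is $(A_{i-1},y_i)$-bounded. A second application shows that it is $(A_i,e)$-bounded. Hence $\Lambda$ is $(\{1\},e)$-bounded.

Let $z$ be a witness, and put $Z=\delta_e(z)\in\bar M$. For each $t\in\Lambda$ we have $Z^nt\in\bar M$ for some $n\ge0$, and so for all larger $n$.

For the other side, write $t=Z^{-j}u$ with $u\in\bar M$. By (5), $t=u\,\delta_e(a)$ for some $a$, and $\delta_e(a)\in\Lambda$. By what we have just proved, $z^na\in P_e$ for large $n$. Its conjugate $az^n$ then lies in $P_e$. Thus $tZ^n=u\,\delta_e(az^n)\in\bar M$. ∎

We now combine the two lemmas.

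**Lemma 5.3.** *There is $Q\in M$, with all its values in $N$, such that for every $t\in\Lambda$ both $\bar Q^nt$ and $t\bar Q^n$ lie in $I$ for all sufficiently large $n$.*

*Proof.* Choose $f\in M$ with $\bar f=Z$. By Lemma 5.1 there is $f'\in M$ such that $Q=f'f$ takes all its values in $N$. Multiplying $f'$ on the left by a constant in $N$, we may assume $Q(e)=1$.

Then $f'(e)=z^{-1}$, so $u=\overline{f'}$ commutes with $Z=\delta_e(z)$. Hence
$$\bar Q^n=u^nZ^n=Z^nu^n.$$
By Lemma 5.2, both $\bar Q^nt$ and $t\bar Q^n$ lie in $\bar M$ for large $n$. If $\bar Q$ were a unit, this would give $\Lambda=\bar M$. So $\bar Q\in I$, and one more factor $\bar Q$ puts both products in $I$. ∎

## 6. Deforming one invariant function into another

Call $f,f'\in M$ *compatible* if, for every $h\in G$, the ideal $I$ contains every $t\in\Gamma^Y$ such that
$$t(y)\in\{f(hy),f'(hy)\}\qquad\text{for all }y\in Y.$$
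Thus we may choose between $f_h$ and $f'_h$ independently in each coordinate.

**Proposition 6.1.** *There are $U\in M$, an integer $\ell\ge1$, and, for each $\tau\in\mathcal T$, a sequence*
$$U=f^{(\tau,0)},\ f^{(\tau,1)},\ \dots,\ f^{(\tau,\ell)}$$
*in $M$ such that consecutive terms are compatible and*
$$f^{(\tau,\ell)}(\tau g)=f^{(\tau,\ell)}(g)\qquad\text{for all }g\in G.$$

*Proof.* Take $Q$ from Lemma 5.3 and put $B=\{1\}\cup Q(G)\cup Q(G)^{-1}$. This is a finite subset of $N$. By Lemma 5.1, $B^Y$ is a finite subset of $\Lambda$.

Let $M_0\subseteq M$ be the monoid generated by the constants in $B$ and the functions $Q_h$, $h\in G$. Each of these generators takes its values in $B$. The monoid $M_0$ is invariant under the maps $f\mapsto f_h$. Its elements take values in the group $\langle B\rangle$, and it contains every constant in $\langle B\rangle$. So if $u,v\in M_0$, the expression in Lemma 2.4 has its constants in $M_0$.

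Say that $u$ *borders* $v$ if $v\in uM_0\cap M_0u$. This relation on $M_0$ is transitive. In Lemma 2.4, both $u$ and $v$ border the element $T(u,v)=T(v,u)$. Therefore any finitely many elements of $M_0$ border a common element.

Call $V\in M_0$ *absorbing* if
$$\overline{V_h}\,t\in I\quad\text{and}\quad t\,\overline{V_h}\in I\qquad\text{for all }h\in G,\ t\in B^Y.$$
Since $I$ is an ideal, any element bordered by an absorbing element is absorbing. Taking $t=1$ shows that an absorbing element is compatible with itself.

*An absorbing element exists.* By Lemma 5.3, choose $n$ such that $\bar Q^nt$ and $t\bar Q^n$ lie in $I$ for all $t\in B^Y$. Choose $U\in M_0$ bordered by every $(Q_g)^n$, $g\in G$. Taking $g=h^{-1}$ shows that $Q^n$ borders $U_h$ for every $h$. Hence $U$ is absorbing.

*Invariant absorbing elements exist.* Fix $\tau\in\mathcal T$. Apply Lemma 2.4 to $U$ and $U_\tau$, and put $V=T(U,U_\tau)$. Since $\tau^2=e$,
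$$V_\tau=T(U_\tau,U)=V.$$
Also $U$ borders $V$, so $V$ is absorbing.

*There is a path from $U$ to $V$.* Let $q$ be one of the generators of $M_0$, and let $w\in M_0$. Then $Uw$ and $Uqw$ are compatible. Indeed, any coordinatewise mixture of their translates by $h$ has, on $Y$, the form
$$\overline{U_h}\;t\;\overline{w_h}\qquad\text{with }t\in B^Y,$$
and this lies in $I$. Similarly, $wV$ and $wqV$ are compatible.

Write $U=p_1\cdots p_a$ and $V=q_1\cdots q_k$ as products of generators. Then consecutive terms of the following sequence are compatible:
$$U,\ \ Uq_k,\ \ Uq_{k-1}q_k,\ \ \dots,\ \ UV,\ \ p_1\cdots p_{a-1}V,\ \ \dots,\ \ p_1V,\ \ V.$$
Do this for every $\tau$, and repeat last terms so that all the sequences have the same length. ∎

## 7. Proof of Theorem D

Take $U$, $\ell$ and the functions $f^{(\tau,j)}$ from Proposition 6.1. Then take $\Omega$ and $\varphi$ from Proposition 4.1, with
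$$L=m(4\ell+5).$$
For each $y\in Y$ choose $\hat y\in\Phi$ with $\rho(\hat y)=y$ and $|\hat y|\le m$. Take $\hat e=1$.

We will construct a function $\psi:\Omega\to\Gamma$ such that
$$t_\omega:=\big(\psi(\omega\hat y)\big)_{y\in Y}\in I\qquad\text{for every }\omega\in\Omega.\tag{6}$$

**Errors of different types are far apart.** Put $E_\omega=\{\omega\hat y:y\in Y\}$. This set contains $\omega$. Make $\Omega$ into a graph by joining two distinct points whenever they lie in a common $E_\omega$. Adjacent points differ by an element of $\Phi$ of length at most $2m$. Distances below are graph distances and may be infinite.

Each error $\varepsilon(\omega,\hat y)$ is either $e$ or a transposition. Say that $\omega$ *has defect* $\tau\in\mathcal T$ if $\varepsilon(\omega,\hat y)=\tau$ for some $y\in Y$. Let $D_\tau$ be the union of the sets $E_\omega$ over all $\omega$ with defect $\tau$. We claim that
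$$\operatorname{dist}(D_\tau,D_{\tau'})>2\ell\qquad\text{if }\tau\ne\tau'.\tag{7}$$

Suppose the distance is at most $2\ell$. Then there are $\omega$ with defect $\tau$ and $\omega'$ with defect $\tau'$ at distance at most $2\ell+2$. So $\omega'=\omega w$ with $|w|\le L-m$. By Proposition 4.1(b), $\tau_\omega=\tau$. For a suitable $y\in Y$, equation (1) gives
$$\tau'=\varepsilon(\omega w,\hat y)=\varepsilon(\omega,w)^{-1}\varepsilon(\omega,w\hat y)\in\{e,\tau\}.$$
Hence $\tau'=\tau$, which proves (7).

**Definition of $\psi$.** By (7), each $\omega$ is within distance $\ell$ of at most one $D_\tau$. Define
$$F^\omega=\begin{cases}f^{(\tau,\ell-j)}&\text{if }\operatorname{dist}(\omega,D_\tau)=j\le\ell,\\ U&\text{if there is no such }\tau,\end{cases}
\qquad\qquad\psi(\omega)=F^\omega(\varphi(\omega)).$$

**Verification of (6).** By the definition of the error,
$$\varphi(\omega\hat y)=\varepsilon(\omega,\hat y)^{-1}\,\varphi(\omega)\,y.$$

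Suppose first that $\omega$ has a defect $\tau$. Then $E_\omega\subseteq D_\tau$, so $F^{\omega\hat y}=f^{(\tau,\ell)}$ for all $y\in Y$. Every error $\varepsilon(\omega,\hat y)$ lies in $\{e,\tau\}$, and $f^{(\tau,\ell)}$ is invariant under $\tau$. Therefore
$$t_\omega(y)=f^{(\tau,\ell)}(\varphi(\omega)y)\qquad(y\in Y).$$
Since $f^{(\tau,\ell)}$ belongs to a compatible pair, $t_\omega\in I$.

Suppose now that $\omega$ has no defect. Then
$$t_\omega(y)=F^{\omega\hat y}(\varphi(\omega)y)\qquad(y\in Y).$$
There are two possibilities.

- Every point of $E_\omega$ is at distance at least $\ell$ from every $D_\tau$. Then all the functions $F^{\omega\hat y}$ equal $U$.
- Some point of $E_\omega$ is at distance less than $\ell$ from some $D_\tau$. Since $E_\omega$ is a clique, the distances of its points from $D_\tau$ are all at most $\ell$ and differ by at most one. So the functions $F^{\omega\hat y}$ are among two consecutive terms of the sequence for $\tau$.

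In both cases, compatibility with $h=\varphi(\omega)$ gives $t_\omega\in I$. This proves (6).

**The contradiction.** Let $H$ be the quotient of $\Phi$ by the kernel of its action on $\Omega$. By Proposition 4.1(a), $H$ is good. Fix $\omega_0\in\Omega$, and apply goodness to the function $\eta\mapsto\psi(\omega_0\eta)$ on $H$. We obtain $d\ge1$, $\eta_1,\dots,\eta_d\in H$ and $c_0,\dots,c_d\in\Gamma$ such that
$$c_0\,\psi(\omega_0\eta_1\eta)\,c_1\cdots\psi(\omega_0\eta_d\eta)\,c_d=1\qquad\text{for all }\eta\in H.$$
Let $\eta$ run through the images of the elements $\hat y$, $y\in Y$. This gives
$$c_0\,t_{\omega_0\eta_1}\,c_1\cdots t_{\omega_0\eta_d}\,c_d=1\qquad\text{in }\Gamma^Y.$$
By (6), the left side lies in the ideal $I$ of non-units of $\bar M$. The right side is a unit. This is a contradiction.

Hence $S_m$ is good. By induction every symmetric group is good, and by Lemma 2.3 every finite group is good. This proves Theorem D, and with it Theorems A and B and Corollary C. ∎

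**Remark.** We have not estimated the block size in Theorem A. By [ILW1, Theorem 2], the least possible block size is unbounded as $m$ grows. Its rate of growth is not determined here.

## References

[BHMS] M. R. Bridson, J. Howie, C. F. Miller III and H. Short, *On the finite presentation of subdirect products and the nature of residually free groups*, Amer. J. Math. 135 (2013), 891–933.

[HS] N. Hindman and D. Strauss, *Algebra in the Stone–Čech Compactification*, 2nd ed., de Gruyter, 2012.

[ILW1] M.-R. Ivan, I. Leader and M. Walters, *Block sizes in the block sets conjecture*, arXiv:2406.01459.

[ILW2] M.-R. Ivan, I. Leader and M. Walters, *Generalised prisms and Euclidean Ramsey theory*, arXiv:2606.13472.

[KK] V. Kanellopoulos and M. Karamanlis, *A Hales–Jewett type property of finite solvable groups*, arXiv:1905.04892.

[Kr] I. Kříž, *Permutation groups in Euclidean Ramsey theory*, Proc. Amer. Math. Soc. 112 (1991), 899–907.

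[LRW] I. Leader, P. A. Russell and M. Walters, *Transitive sets in Euclidean Ramsey theory*, J. Combin. Theory Ser. A 119 (2012), 382–396.

[Ne] V. Nekrashevych, *Self-Similar Groups*, American Mathematical Society, 2005.

[O] OpenAI, *A classification of finite Euclidean Ramsey configurations*, preprint, 2026.

[P1] D. Pálvölgyi, *A nearcircumsphere-Ramsey theorem for solvable transitive configurations*, arXiv:2608.10865.

[P2] D. Pálvölgyi, *A cyclic non-Ramsey heptagon*, arXiv:2609.23327.

[Sa] A. Sagdeev, *Ramsey sets are canonically Ramsey*, arXiv:2611.20270.
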